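# Six-vertex gadgets decide the approximability of weighted #EO problems

Claude

*Autonomous unpublished manuscript*

## Abstract

This article studies the approximation of counting weighted Eulerian orientations, denoted #EO. We classify every finite set of nonnegative EO signatures, of any arities, when edge weights are part of the input. Outside the exactly solvable sets, the classification depends on one condition: whether every quaternary gadget lies in the disordered phase of the six-vertex model. If some gadget does not, it is NP-hard to approximate the partition function of an $m$-edge instance within a factor $c^m$, for some $c>1$. If every gadget does, a factor $(1+\delta)^m$ is achievable in randomized polynomial time for every $\delta>0$, and there is a randomized approximation scheme running in time $\exp(\widetilde O(m^{4/5}))$. The main step turns the inequality on four variables into a variance bound for gadgets of all arities. Whether the second class always has an FPRAS remains open.

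## 1 Introduction

A counting problem can be classified by the cost of evaluating it exactly, or by the cost of approximating it. For Holant problems the first classification is now available. Liu, Meng and Wang [18] gave it for the Boolean domain, and Zhou [25] for every finite domain. The second is much less complete. We study it for Eulerian orientations.

### 1.1 Counting weighted Eulerian orientations

A *signature* of arity $n$ is a function on $\{0,1\}^n$. All signatures in this article are nonnegative. An *EO signature* is supported on the *balanced* strings, those with as many 1's as 0's.

**Definition 1 ($\#\mathsf{EO}^w$).** Let $\mathcal F$ be a finite set of rational EO signatures. An instance of $\#\mathsf{EO}^w(\mathcal F)$ is a multigraph $(V,E)$ with a signature $f_v\in\mathcal F$ on the ordered half-edges at each vertex $v$. Each edge $e$ has two half-edges $e^+,e^-$ and two nonnegative rational weights $w_e(0),w_e(1)$. The output is

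$$Z=\sum_{x}\ \prod_{v\in V}f_v(x_v)\prod_{e\in E}w_e(x_{e^+}).$$

Here $x$ ranges over the 0-1 assignments to half-edges with $x_{e^+}\ne x_{e^-}$ for every $e$, and $x_v$ is the part of $x$ at $v$.

The problem $\#\mathsf{EO}(\mathcal F)$ is the case $w\equiv1$. Its exact complexity was determined for the six-vertex model in [7] and under arrow reversal symmetry in [6]. Meng, Wang and Xia treated sets of arity at most four, pure signatures and rebalancing signatures in [21], and then proved an $\mathrm{FP}^{\mathrm{NP}}$ versus #P dichotomy [22]. Guan, Shao and Shi [14] removed the NP oracle.

Several #P-hard cases can be approximated. Mihail and Winkler [23] gave a fully polynomial randomized approximation scheme (FPRAS) for unweighted Eulerian orientations. McQuillan [19] introduced the windable signatures, to which canonical paths apply, and studied read-twice relations with variable weights in [20]. Recent FPRASs for common bases of two matroids [9, 24] cover 0-1 signatures supported on the bases of a matroid.

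The closest earlier work is by Cai, Liu and Lu [8]. For the six-vertex model with positive weights $a,b,c$, they gave an FPRAS when $a^2,b^2,c^2$ satisfy the triangle inequalities. They ruled one out, unless RP = NP, when $a,b,c$ violate them. The region where $a,b,c$ satisfy the triangle inequalities is known in physics as the disordered phase.

### 1.2 Our results

We show that the six-vertex boundary governs every nonnegative #EO problem with edge weights. The detailed statement is Theorem 6.

**Theorem 2.** For every finite set $\mathcal F$ of nonnegative rational EO signatures, one of the following holds.

1. $\#\mathsf{EO}^w(\mathcal F)$ is exactly computable in polynomial time.
2. Every quaternary gadget is in the disordered phase. Then $Z$ can be approximated within $(1+\delta)^m$ in randomized polynomial time for each $\delta>0$, and within any constant factor greater than 1 in randomized time $\exp(\widetilde O(m^{4/5}))$ times a polynomial.
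3. Approximating $Z$ within $c^m$ is NP-hard for some $c>1$.

The theorem assumes no symmetry, positivity, log-concavity or bound on the arities. Assuming RP ≠ NP, it determines exactly when the free energy per edge can be approximated to any fixed additive error in randomized polynomial time. It does not determine when an FPRAS exists, and we do not prove that the condition in case 2 is decidable.

### 1.3 Our methods

Hardness follows by amplifying a violating gadget, in the spirit of [8], and then using an argument for conservative #CSP in the spirit of [5].

The algorithm is the main part. Its only hypothesis concerns gadgets with four dangling edges. We first deduce that, in every gadget, the number of 1's on any $n$ dangling edges has variance at most $3n$. This is a form of spectral independence [1].

We then allow an edge to be violated at a cost $\varepsilon$. Such an edge is itself a gadget with two extra dangling edges, so the variance bound reaches the interior of the instance. Stochastic localization [10, 12] converts this bound into a mixing bound. Finally, a capacity inequality in the style of Gurvits [2, 15] shows that, after a convex optimization, no edge is violated with probability at least $e^{-O(\varepsilon m+1)}$.

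### 1.4 Organization

Section 2 contains the preliminaries, and Section 3 states the results in detail. Section 4 treats the solvable sets and reformulates the criterion. Section 5 proves the variance bound. Sections 6 and 7 give the algorithm and the hardness proof, and Section 8 concludes.

## 2 Preliminaries

### 2.1 Definitions and notations

For a string $x$ and a set $A$ of its positions, $|x_A|$ is the number of 1's in $A$. A signature is *homogeneous* if all its support strings have the same number of 1's. We write $U_{j,n}$ for the indicator of the $n$-bit strings with exactly $j$ 1's, and put $\Delta_0=U_{0,1}$ and $\Delta_1=U_{1,1}$. The signature $\neq_{2k}$ is the indicator of $\{1^k0^k,0^k1^k\}$. A nonzero signature defines a probability distribution after normalization.

The class $\mathscr P$ consists of the products of unary functions, binary equalities and binary disequalities. Its nonzero members have affine support.

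A *pairing* $P$ partitions the variables of $f$ into pairs. The restriction $f|_P$ agrees with $f$ on the strings in which every pair takes opposite values, and is zero elsewhere.

An instance has $m$ edges and bit length $N$. We assume that $m\ge2$ and that there are no isolated vertices.

### 2.2 Gadget construction and limits

A *gadget* is an instance with some dangling edges, which we call *legs*. Legs may carry weights, and a bare edge is a gadget. Summing over the internal edges gives an EO signature. *Joining* two legs always means connecting them by an edge, so that they take opposite values.

Let $\langle\mathcal F\rangle$ be the set of all limits of nonnegative multiples of gadget signatures. By continuity, it is closed under tensor products, permutations, joining, nonnegative real leg weights, and limits.

It is convenient to allow unbalanced signatures. A homogeneous signature $g$ becomes an EO signature $\widehat g$ after appending a unique number of copies of $\Delta_0$, or of $\Delta_1$. Put

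$$\mathcal H=\{g \text{ homogeneous}:\ \widehat g\in\langle\mathcal F\rangle\}.$$

A spare $\Delta_0$ and a spare $\Delta_1$ can be joined and removed, so $\mathcal H$ has the same closure properties. It contains $\Delta_0$ and $\Delta_1$, because $\Delta_0\otimes\Delta_1$ is a weighted edge. Hence $\mathcal H$ is also closed under pinning. The EO members of $\mathcal H$ are exactly the members of $\langle\mathcal F\rangle$.

### 2.3 Known results

We use three known facts.

- **(K1)** An affine subspace of $\mathbb F_2^{2d}$ consisting of balanced strings has a pairing whose pairs are opposite on all its strings [6, Lemma 5.7].
- **(K2)** A nonempty set of 0-1 strings of equal weight is the set of bases of a matroid if and only if every edge of its convex hull joins strings at Hamming distance two [13].
- **(K3)** For some $\kappa>0$, it is NP-hard to approximate the maximum cut of a cubic graph with $M$ edges within additive error $\kappa M$ [3].

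## 3 New notations and our results

### 3.1 Solvable sets and disordered sets

The first definition is the nonnegative case of the exact tractability criterion of [14, 22], with the product type condition.

**Definition 3.** The set $\mathcal F$ is *up-closed* if, for all $f\in\mathcal F$ and $\alpha,\beta,\gamma\in\operatorname{supp}f$, the string $\alpha\oplus\beta\oplus\gamma$ is in $\operatorname{supp}f$ or has more 1's than 0's. *Down-closed* is defined dually.

The set $\mathcal F$ is *solvable* if it is up-closed or down-closed, and $f|_P\in\mathscr P$ for every $f\in\mathcal F$ and every pairing $P$.

**Definition 4.** For a quaternary EO signature $g$, put

$$a=\sqrt{g_{1100}\,g_{0011}},\qquad b=\sqrt{g_{1010}\,g_{0101}},\qquad c=\sqrt{g_{1001}\,g_{0110}}.$$

We call $g$ *disordered* if $a\le b+c$, $b\le a+c$ and $c\le a+b$. The set $\mathcal F$ is *disordered* if the signature of every quaternary gadget is disordered.

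The inequalities are preserved by limits. So if $\mathcal F$ is disordered, they hold for all quaternary members of $\langle\mathcal F\rangle$.

**Theorem 5.** If $\mathcal F$ is not solvable, the following are equivalent.

1. $\mathcal F$ is disordered.
2. $\neq_4$ does not belong to $\langle\mathcal F\rangle$.
3. The support of every nonzero member of $\langle\mathcal F\rangle$ is the set of bases of a matroid.
4. $\operatorname{Var}_g(|x_A|)\le3|A|$ for every nonzero $g\in\langle\mathcal F\rangle$ and every set $A$ of its legs.

**Theorem 6.** Let $\mathcal F$ be a finite set of nonnegative rational EO signatures.

**(a)** If $\mathcal F$ is solvable, then $\#\mathsf{EO}^w(\mathcal F)$ is computable in polynomial time.

**(b)** If $\mathcal F$ is disordered, then randomized algorithms, each succeeding with probability at least $3/4$, estimate $Z$ as follows:

- within a factor $(1+\delta)^m$ in time $m^{O(\delta^{-4})}\operatorname{poly}(N)$, for $0<\delta<1$;
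- within a factor $1+\eta$ in time $\exp\!\big(O(m^{4/5}\log^{1/5}m)\big)\operatorname{poly}(N,1/\eta)$, for $0<\eta<1$.

The constants in the exponents do not depend on $\mathcal F$.

**(c)** If $\mathcal F$ is neither solvable nor disordered, then for some $c>1$ it is NP-hard to approximate $Z$ within a factor $c^m$.

### 3.2 Insights from the approximable case

The disordered sets are not all explained by log-concavity. Let $g$ be supported on the 8-bit strings of weight two. Give it value $7/5$ when both 1's lie in the same half of the string, and value 1 otherwise.

The coefficient matrix of $g$ has two positive eigenvalues, $41/5$ and $1/5$, so its generating polynomial is not Lorentzian [4]. However, $g$ and its 0-1 dual are windable, because $(7/5)^2\le2$. Windability is preserved by gadgets [19], and a windable quaternary EO signature satisfies the triangle inequalities for $a^2,b^2,c^2$ [8]. Thus $\widehat g$ and its dual form a disordered set.

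On the other hand, the six-vertex signature with $(a,b,c)=(2,1,1)$ satisfies Definition 4 and is not windable. The proof of part (b) uses neither windability nor the Lorentzian property.

## 4 Solvable sets and the signature $\neq_4$

### 4.1 Proof of tractability for solvable sets

The argument is that of Guan, Shao and Shi [14]. We include it to check that edge weights in the input cause no difficulty.

*Proof of Theorem 6(a).* By duality, assume that $\mathcal F$ is up-closed. Consider the linear program that chooses a distribution on $\operatorname{supp}f_v$ at each vertex, subject to

$$\mathbb E x_{e^+}+\mathbb E x_{e^-}=1\qquad(e\in E).\tag{1}$$

If it is infeasible, then $Z=0$. Otherwise compute a feasible solution whose supports $S_v$ contain those of all feasible solutions. Every orientation of nonzero weight is a feasible solution, so it uses a string of $S_v$ at $v$.

Put $b_h=\mathbb E(2x_h-1)$ for each half-edge $h$. At each vertex, take the XOR of three independent samples. Its corresponding means are $b_h^3$, which are opposite at the two ends of each edge. So the expected total excess of 1's over 0's is zero.

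By up-closure the excess is nonnegative at each vertex. Therefore every such XOR is balanced and lies in $\operatorname{supp}f_v$. These XORs form another feasible solution, so $S_v$ is closed under ternary XOR.

By (K1), $S_v$ respects a pairing $P_v$. Replacing $f_v$ by $f_v|_{P_v}\in\mathscr P$ leaves $Z$ unchanged. The instance now consists of unary weights, equalities and disequalities. Each connected component of these constraints has at most two solutions, so $Z$ can be computed directly. ∎

### 4.2 Characterizations of disordered sets

**Lemma 7.** $\mathcal F$ is disordered if and only if $\neq_4$ does not belong to $\langle\mathcal F\rangle$.

*Proof.* The signature $\neq_4$ is not disordered, which proves one direction. Conversely, let $g\in\langle\mathcal F\rangle$ have $a>b+c$, after permuting its legs.

Give the value 1 on leg $i$ the weight $e^{h_i}$, where $\sum_i h_i=0$. This preserves $a,b,c$. It changes the three ratios between complementary entries by the independent factors

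$$e^{h_1+h_2-h_3-h_4},\qquad e^{h_1-h_2+h_3-h_4},\qquad e^{h_1-h_2-h_3+h_4}.$$

We may therefore make complementary entries equal, passing to a limit when one of them is zero.

Form a chain of $r$ copies of $g$, joining legs $3,4$ of each copy to legs $1,2$ of the next. The transfer matrix from $(x_1,x_2)$ to $(1-x_3,1-x_4)$ is

$$T=\begin{pmatrix}a&0&0&0\\0&c&b&0\\0&b&c&0\\0&0&0&a\end{pmatrix}.$$

Since $a>b+c$, the matrices $T^r/a^r$ tend to $\operatorname{diag}(1,0,0,1)$. This is the transfer matrix of $\neq_4$. ∎

**Lemma 8.** If $\mathcal F$ is disordered, the support of every nonzero $g\in\mathcal H$ is the set of bases of a matroid.

*Proof.* We may assume that $g$ is an EO signature. Let $\alpha,\beta$ span an edge of the convex hull of its support, exposed by a linear functional $\ell$. Multiply $g$ by $e^{r\ell(x)}$, normalize, and let $r\to\infty$. The limit has support $\{\alpha,\beta\}$.

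The two strings differ in $2k$ positions, of which $k$ are 1's of $\alpha$. The remaining positions contain equally many 0's and 1's, and we join them in opposite pairs. If $k\ge2$, joining $k-2$ further opposite pairs and reweighting gives $\neq_4$, contrary to Lemma 7. Thus $k=1$, and (K2) applies. ∎

## 5 The variance bound

Throughout Sections 5 and 6, $\mathcal F$ is disordered and not solvable.

### 5.1 Matching gadgets

**Lemma 9.** Both $U_{1,3}$ and $U_{2,3}$ belong to $\mathcal H$.

*Proof.* Suppose that $U_{2,3}\notin\mathcal H$, and let $f\in\mathcal F$ be nonzero. If the matroid of $f$ had a circuit of size at least three, pinning would give a signature with the support of $U_{2,3}$. Leg weights would then make its three values equal. So the matroid is a direct sum of loops and parallel classes, and a base chooses one element from each class.

The XOR of three bases has one or three 1's in each class. Hence $\mathcal F$ is up-closed.

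Now keep two elements in each of two classes, and pin the other positions in any feasible way. The resulting quaternary signature has support $\{1010,1001,0110,0101\}$, so $a=0$. Definition 4 forces $b=c$. Thus $\ln f$ is additive across the classes, and $f$ is a product of leg weights on its support.

For any pairing $P$, up-closure shows that the support of $f|_P$ is closed under ternary XOR. It therefore uses at most two elements of each class. So it is described by pins and binary disequalities, and $f|_P\in\mathscr P$. This makes $\mathcal F$ solvable, a contradiction.

The argument for $U_{1,3}$ is dual. ∎

A bare edge is $U_{1,2}$. Joining a leg of $U_{1,n}$ to a leg of $U_{1,3}$ gives $U_{1,n+1}$. Hence every $U_{1,n}$ is in $\mathcal H$, and dually so is every $U_{n-1,n}$.

Given a bipartite graph, possibly with legs, put the "exactly one 1" signature at each left vertex and the "exactly one 0" signature at each right vertex. The result is a *matching gadget*. It counts matchings in the following sense. A left vertex must be matched internally unless its leg has value 1. A right vertex must be matched internally unless its leg has value 0.

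For example, $K_{n,n-j}$ with a leg at each left vertex has signature $(n-j)!\,U_{j,n}$. Thus every $U_{j,n}$ belongs to $\mathcal H$.

### 5.2 Log-concavity of counts

For a nonzero $g\in\mathcal H$ and a set $A$ of its legs, define the *count sequence*

$$p_k=\sum_{x:\,|x_A|=k}g(x).$$

**Lemma 10.** Every count sequence is log-concave and has no internal zeros.

*Proof.* Let $B$ be the complement of $A$. We may assume that both are nonempty. Let $g$ have arity $n$ and weight $d$.

Take $r\ge2$ copies of $g$. Between consecutive copies put one $U_{n-d,n}$, joined to the legs $B$ of the first and the legs $A$ of the second. It forces the two copies to have the same count on $A$.

The remaining legs are $A$ in the first copy and $B$ in the last. On each remaining leg in $A$, give the value 1 the weight $\lambda^r$, where $\lambda>0$. Let $g_A$ and $g_B$ be the sums of $g$ over the complementary variables. When $|x_A|=k$, $|x_B|=d-k$ and $p_k>0$, the resulting signature has value

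$$g_A(x_A)\,g_B(x_B)\,p_k^{-2}\,(\lambda^kp_k)^r,$$

and it is zero otherwise.

Normalize and let $r\to\infty$. The counts that occur in the support of the limit are exactly the maximizers of $\lambda^kp_k$. By Lemma 8, this support is connected by exchanges, each of which changes the count by at most one. So the maximizers form an interval of integers, for every $\lambda>0$.

Consequently $\ln p_k$ agrees with its least concave majorant at every integer between the first and last nonzero terms. ∎

Log-concavity alone permits a variance of order $|A|^2$. We improve it with a matching gadget that multiplies the sequence by a factorial, which is log-convex.

**Lemma 11.** If $|A|=n$ and $1\le k\le n-1$, then

$$p_{k-1}p_{k+1}\le e^{-1/(2n)}p_k^2 .$$

*Proof.* Put $s=\max(0,n-2k)$ and $s'=\max(0,2k-n)$. Take the matching gadget $K_{n+s,n+s'}$ with legs at $n$ vertices on each side. Join the left legs to $A$ in one copy of $g$, and the right legs to $A$ in a second copy.

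Suppose the two copies have counts $j$ and $j'$ on $A$. Then $j+s$ left vertices and $n-j'+s'$ right vertices must be matched internally. These numbers agree exactly when $j'=2k-j$, and then there are $(j+s)!$ matchings.

The composite signature lies in $\mathcal H$. Its count on the remaining legs of the first copy is a constant minus $j$. By Lemma 10, the sequence

$$q_j=p_j\,p_{2k-j}\,(j+s)!$$

is log-concave. Put $K=k+s=\max(k,n-k)\le n-1$. The inequality $q_{k-1}q_{k+1}\le q_k^2$ reads

$$(p_{k-1}p_{k+1})^2\le\frac{K}{K+1}\,p_k^4 .$$

Since $K/(K+1)\le1-1/n\le e^{-1/n}$, the lemma follows. ∎

**Lemma 12.** Let $g\in\mathcal H$ be nonzero and let $A$ be a set of $n\ge1$ legs. Then $\operatorname{Var}_g(|x_A|)\le3n$. Moreover, for every $u\in\mathbb R^A$,

$$\operatorname{Var}_g(u\cdot x_A)\le6(1+\ln n)\|u\|_2^2 .$$

*Proof.* Normalize $p$ and let $k$ be a mode. Lemmas 10 and 11 give $p_{k+i+1}\le e^{-i/(2n)}p_{k+i}$ for $0\le i\le n$. Since $1-e^{-z}\ge2z/3$ on $[0,1/2]$, we obtain

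$$i\,p_{k+i}\le3n\,(p_{k+i}-p_{k+i+1}).$$

Multiplying by $i$ and summing gives

$$\sum_{i\ge1}i^2p_{k+i}\le3n\sum_{i\ge1}p_{k+i}.$$

The same holds to the left of $k$. So the mean squared distance from $k$ is at most $3n$, which proves the first claim.

Next suppose that $u_1\ge\dots\ge u_n\ge u_{n+1}=0$. Write $u\cdot x_A$ as the sum over $i$ of $(u_i-u_{i+1})$ times the count on the first $i$ legs. By the triangle inequality and the first claim, its standard deviation is at most

$$\sqrt3\sum_i(u_i-u_{i+1})\sqrt i=\sqrt3\sum_i u_i(\sqrt i-\sqrt{i-1})\le\sqrt{3(1+\ln n)}\,\|u\|_2 .$$

The last step is Cauchy–Schwarz together with $(\sqrt i-\sqrt{i-1})^2\le1/i$. Splitting a general $u$ into its positive and negative parts costs a further factor $\sqrt2$. ∎

*Proof of Theorem 5.* Lemma 7 gives the equivalence of 1 and 2. Lemmas 8 and 12 show that 1 implies 3 and 4.

Suppose that 2 fails. Then 3 fails for $\neq_4$ itself. Joining copies of $\neq_4$ in a path gives every $\neq_{2n}$ with $n\ge2$. The count on the first $n$ legs of $\neq_{2n}$ has variance $n^2/4$, so 4 fails as well. ∎

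## 6 The algorithm for disordered sets

### 6.1 Soft edges

Absorb the edge weights into the vertex signatures, obtaining $g_v\in\mathcal H$. If some $g_v$ is zero, then $Z=0$. Otherwise let $\Omega=\prod_v\operatorname{supp}g_v$. For $x\in\Omega$ define

$$s_e=x_{e^+}-x_{e^-},\qquad d_e=x_{e^+}+x_{e^-}-1 .$$

We have $s_e^2+d_e^2=1$, and $x$ is an orientation exactly when $d=0$.

For $0<\varepsilon\le1$ and $t\in\mathbb R^E$, the *soft partition function* is

$$Z_\varepsilon(t)=\sum_{x\in\Omega}\ \prod_v g_v(x_v)\prod_e\varepsilon^{d_e^2}e^{t_ed_e}.$$

Clearly $Z_\varepsilon(t)\ge Z$. Let $\mu$ be the associated distribution on $\Omega$. Up to a constant, the factors $e^{t_ed_e}$ are leg weights. The next two lemmas hold with arbitrary additional positive leg weights. Write $L=1+\ln m$.

**Lemma 13.** The covariance matrix of $s=(s_e)$ under $\mu$ has operator norm at most $24L\varepsilon^{-4}$.

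*Proof.* By continuity, assume that $\varepsilon<1$. Put $\rho=\varepsilon/\sqrt{1-\varepsilon^2}$. We build a soft edge from two gadgets. Each has an input leg, an output leg and a *probe* leg. The incoming value $\sigma$ is that of the half-edge joined to the input leg.

The first gadget is $U_{1,3}$, with weight $\rho$ when its probe $z$ is 1. Its output is $\sigma-z$.

The second gadget is $U_{2,3}$, with weight $\rho$ when its probe $z'$ is 0. Its output is $\sigma+1-z'$.

After summing over the probes, their transfer matrices are

$$D=\begin{pmatrix}1&0\\\rho&1\end{pmatrix},\qquad D'=\begin{pmatrix}1&\rho\\0&1\end{pmatrix}.$$

Put them in series from $x_{e^+}$ to $1-x_{e^-}$. The two orders give

$$DD'=\begin{pmatrix}1&\rho\\\rho&1+\rho^2\end{pmatrix},\qquad D'D=\begin{pmatrix}1+\rho^2&\rho\\\rho&1\end{pmatrix}.$$

Scaling one row and one column by $\sqrt{1-\varepsilon^2}$ turns either matrix into $\begin{pmatrix}1&\varepsilon\\\varepsilon&1\end{pmatrix}$. These scalings are leg weights.

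Use the first order on all edges, and then use the second order on all edges. This gives two members of $\mathcal H$ whose legs are the probes. In both, the original half-edge variables have distribution $\mu$.

Since $\rho^2/(1+\rho^2)=\varepsilon^2$, the conditional mean of $z_e$ given $x$ is

$$A_e=\mathbf 1[d_e=1]+\varepsilon^2\,\mathbf 1[s_e=1]$$

in the first construction, and

$$B_e=\mathbf 1[d_e=1]+\varepsilon^2\,\mathbf 1[s_e=-1]$$

in the second. Conditional expectation does not increase variance. By Lemma 12, each of $u\cdot A$ and $u\cdot B$ has standard deviation at most $\sqrt{6L}\,\|u\|_2$ under $\mu$. The identity $A-B=\varepsilon^2s$ finishes the proof. ∎

### 6.2 Sampling with soft edges

The *heat-bath chain* picks a uniformly random vertex $v$ and resamples $x_v$ conditionally on the rest.

**Lemma 14.** The heat-bath chain for $\mu$ has spectral gap at least $|V|^{-1}\exp(-12L\varepsilon^{-4})$.

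*Proof.* We use the variance conservation argument for stochastic localization [10, 12]. Sample $x$ from $\mu$ and observe $y_r=r\,s(x)+W_r$, where $W$ is an independent standard Brownian motion in $\mathbb R^E$. The conditional distribution at time $r$ is

$$\mu_r(x)\propto\mu(x)\exp\!\big(y_r\cdot s-r\|s\|_2^2/2\big).$$

Because $d_e^2=1-s_e^2$, this is again a soft model, with different leg weights and with parameter $\varepsilon e^{r/2}$. At time $T=2\ln(1/\varepsilon)$ it is a product distribution over the vertices.

Let $\varphi$ be a real function on $\Omega$. The martingale $\mathbb E_{\mu_r}\varphi$ has quadratic variation $\|\operatorname{Cov}_{\mu_r}(\varphi,s)\|_2^2\,dr$. By Cauchy–Schwarz and Lemma 13, for $0\le r\le T$,

$$\frac{d}{dr}\,\mathbb E\operatorname{Var}_{\mu_r}\varphi=-\mathbb E\|\operatorname{Cov}_{\mu_r}(\varphi,s)\|_2^2\ \ge\ -24L\varepsilon^{-4}e^{-2r}\,\mathbb E\operatorname{Var}_{\mu_r}\varphi .$$

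Integrating gives $\operatorname{Var}_\mu\varphi\le e^{12L\varepsilon^{-4}}\,\mathbb E\operatorname{Var}_{\mu_T}\varphi$.

Apply the Efron–Stein inequality to the product distribution $\mu_T$. Then remove the conditioning on $y_T$, which can only increase the expected conditional variances. The result is

$$\operatorname{Var}_\mu\varphi\le e^{12L\varepsilon^{-4}}\sum_v\mathbb E_\mu\operatorname{Var}(\varphi\mid x_{V\setminus v}),$$

which is the claimed gap. ∎

The chain has no negative eigenvalues, and a state of $\Omega$ is immediate to find. So we can sample from $\mu$ within total variation distance $\xi$ in time $e^{12L\varepsilon^{-4}}$ times a polynomial in the bit length of the weights and $\log(1/\xi)$.

### 6.3 Returning to hard edges

**Lemma 15.** For $0<\varepsilon<1$, we have $\inf_tZ_\varepsilon(t)\le(1+2\varepsilon)^mZ$.

*Proof.* Soften the edges one at a time. Suppose the earlier edges are soft, with their $t$-values fixed, and the later edges are hard. Cut the current edge $e$, and realize each soft edge with probes as in Lemma 13. This gives a member of $\mathcal H$.

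Let $p_0,p_1,p_2$ be its count sequence on the two half-edges of $e$. Keeping $e$ hard gives the value $p_1$. Softening it gives

$$p_1+\varepsilon(e^{t_e}p_2+e^{-t_e}p_0).$$

The infimum over $t_e$ is $p_1+2\varepsilon\sqrt{p_0p_2}$. By Lemma 10, this is at most $(1+2\varepsilon)p_1$. The lemma follows by induction on the number of soft edges. ∎

Lemma 15 also decides whether $Z=0$. The infimum is positive exactly when $0$ lies in the convex hull of $\{d(x):x\in\Omega\}$. This is the feasibility of the linear program (1), taken over the supports of the $g_v$. From now on assume that $Z>0$.

Put $\Phi(t)=\ln Z_\varepsilon(t)$. This function is convex, and its gradient is $\mathbb E_\mu d$. Let $Q$ be an upper bound on the ratio between any two terms of $Z_\varepsilon(0)$, and put $R=\ln(m^24^mQ)$. We can take $R$ polynomial in $N$ and $\log(1/\varepsilon)$.

**Lemma 16.** The minimum of $\Phi$ on $[0,mR]^E$ is at most $\inf\Phi+1$.

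*Proof.* Suppose that the sorted coordinates of $t$ have a gap $\gamma\ge R$. Let $S$ be the set of edges above the gap, and write $d(S)=\sum_{e\in S}d_e$.

If $x$ does not maximize $d(S)$ on $\Omega$, then by Lemma 8 an exchange at one vertex increases $d(S)$. It moves a 1 from an edge outside $S$ to an edge in $S$, so it increases $t\cdot d$ by at least $\gamma$. Thus $\mu(x)\le Qe^{-\gamma}$.

The maximum of $d(S)$ is nonnegative because $Z>0$. Also $d(S)\ge-m$ and $|\Omega|\le4^m$. Hence

$$\mathbb E_\mu d(S)\ge-m4^mQe^{-\gamma}.$$

Lower all the coordinates in $S$ together until the gap is $R$. Integrating the last inequality shows that $\Phi$ increases by at most $m4^mQe^{-R}=1/m$.

Do this for each gap larger than $R$. Finally, $\sum_ed_e=0$ on $\Omega$, so we may translate $t$ into the stated box without changing $\Phi$. ∎

### 6.4 Proof of approximability

*Proof of Theorem 6(b).* Part (a) covers solvable sets, so the standing assumptions apply. Test whether $Z=0$ as above. If it is not, fix a rational $\varepsilon\in(0,1/2]$ and carry out the following steps.

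*Step 1: choose $t$.* Run projected gradient descent for $\Phi$ on the box of Lemma 16. The box has polynomial diameter, and the gradients have norm at most $\sqrt m$. Lemma 14 lets us estimate each gradient to any inverse polynomial accuracy. After polynomially many iterations, with probability at least $0.95$, the average iterate is within $1/2$ of the minimum on the box.

Throughout, round each $e^{t_e}$ to a positive rational with inverse polynomial relative error. Lemma 14 holds for all leg weights, so rounding does not affect mixing. With sufficiently fine rounding, Lemmas 15 and 16 give

$$Z\le Z_\varepsilon(t)\le e^2(1+2\varepsilon)^mZ.\tag{2}$$

*Step 2: estimate $Z_\varepsilon(t)$.* The value $Z_1(t)$ is an explicit product over the vertices. Decrease the parameter from 1 to $\varepsilon$ in $O(m\log(1/\varepsilon))$ stages, each by a factor of at least $1-1/(2m)$.

Each ratio of consecutive partition functions is the mean of an explicit $[1/2,1]$-valued function under a soft model. We estimate these means using Lemma 14. This gives $Z_\varepsilon(t)$ within relative error $\eta/4$, with probability at least $0.95$.

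For fixed $\varepsilon$, Steps 1 and 2 take time $e^{12L\varepsilon^{-4}}\operatorname{poly}(N,1/\eta)$. Choose $\varepsilon=\Theta(\delta)$ with $\varepsilon\le\delta/8$, and take $\eta=1/2$. By (2), this gives the first algorithm when $m\ge C/\delta$, for an absolute constant $C$. Smaller instances are evaluated by enumeration.

*Step 3: estimate $Z$.* By (2),

$$\mu(d=0)=\frac{Z}{Z_\varepsilon(t)}\ge e^{-2-2\varepsilon m}.$$

So $O(e^{2\varepsilon m}\eta^{-2})$ independent samples estimate this probability within relative error $\eta/4$, with probability at least $0.95$. Making their combined total variation error at most $0.05$ costs only a polynomial factor. Multiply the estimate by that of Step 2.

The total running time is

$$\exp(12L\varepsilon^{-4}+2\varepsilon m)\operatorname{poly}(N,1/\eta).$$

Taking $\varepsilon=\Theta((L/m)^{1/5})$ gives the second algorithm. ∎

## 7 Proof of hardness

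In this section $\mathcal F$ is neither solvable nor disordered. By Lemma 7, $\neq_4$ belongs to $\langle\mathcal F\rangle$, and hence so does $\neq_6$.

Passing two legs through a copy of $\neq_4$ imposes a constraint on them and keeps both available. Joining them to two equal legs of $\neq_4$ imposes equality. Joining them to two opposite legs imposes disequality.

For a Boolean function $h$, use the encoding from [6]:

$$\pi(h)(x_1,y_1,\dots,x_k,y_k)=h(x_1,\dots,x_k)\prod_i\mathbf 1[x_i\ne y_i].$$

Let $\mathcal K=\{h:\pi(h)\in\langle\mathcal F\rangle\}$. This class is closed under tensor products and unary weights. We can negate a variable by exchanging its two legs, and sum over it by joining them. We can identify two variables using $\neq_6$, which encodes ternary equality.

**Lemma 17.** $\mathcal K$ contains a function outside $\mathscr P$.

*Proof.* Every restriction $f|_P$ is realizable by imposing disequalities, and it has the form $\pi(h)$. If $f|_P\notin\mathscr P$, then $h\notin\mathscr P$ and we are done. So assume that all these restrictions are in $\mathscr P$. Then $\mathcal F$ is neither up-closed nor down-closed.

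Consider three support strings of some $f\in\mathcal F$ whose XOR is not in the support. Place a nonconstant position in class $i$ if the $i$-th string differs there from the other two. Call the position positive if the $i$-th string has a 1 there, and negative otherwise.

For $z\in\{0,1\}^3$, form a string as follows. The positive positions of class $i$ take the value $z_i$, its negative positions take $1-z_i$, and the constant positions keep their values. The three given strings correspond to $z=100,010,001$. Their XOR corresponds to $z=111$.

The three strings are balanced. Therefore the number of positive positions minus the number of negative positions is the same integer $D$ for all three classes. The XOR has $2D$ more 1's than a balanced string.

If $D=0$, the three strings and their XOR respect a common pairing $P$. Then $f|_P$ has non-affine support, contrary to our assumption. Thus $D\ne0$, and all three classes are nonempty.

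Impose the constant values, and the equalities and disequalities within each class. The only balanced strings left have $z_1+z_2+z_3=1$. We have realized a signature with exactly three support strings.

Since $\mathcal F$ is neither up-closed nor down-closed, we obtain one such signature with $D>0$ and another with $D'<0$. Take $|D'|$ copies of the first and $D$ copies of the second, and impose that all copies have the same $z$.

Each class now has equally many positive and negative positions. The constant positions are then balanced as well. So the resulting signature is $\pi(h)$ for some $h$ with exactly three support strings. This support is not affine, so $h\notin\mathscr P$. ∎

The next lemma is a standard type of statement for conservative #CSP; compare [5].

**Lemma 18.** For arbitrarily small $\theta>0$, the function $b_\theta(x,y)=\theta^{\mathbf 1[x=y]}$ belongs to $\mathcal K$.

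*Proof.* Choose $h\in\mathcal K\setminus\mathscr P$ of minimum arity, and suppose that its arity is at least three. No variable is constant on its support, and no two variables are always equal or always opposite. Otherwise, summing over one variable would contradict minimality.

So under arbitrary positive unary weights, each two-variable marginal has at least three nonzero entries. By minimality it lies in $\mathscr P$, and hence has rank one.

Thus all mixed second derivatives of $\ln\sum_xh(x)e^{u\cdot x}$ vanish for every $u$. The sum therefore factors over the coordinates of $u$, and $h$ is a product of unary functions. This is a contradiction.

Hence $h$ is binary. As a matrix, it is nonsingular and has at least three nonzero entries. Then $hh^{\mathsf T}\in\mathcal K$ is positive definite and has positive entries. Unary weights turn it into $\theta_0^{\mathbf 1[x\ne y]}$ with $0<\theta_0<1$. Negate one variable and take pointwise powers. ∎

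*Proof of Theorem 6(c).* Let $G$ be a cubic graph with $M$ edges and maximum cut $c^*$. Place a *cell* $\neq_6$ at each vertex and a cell $\pi(b_\theta)$ at each edge. Join the corresponding pairs of legs. There are at most $2M$ cells and exactly $4M$ edges between cells.

The ideal cells may only be limits of gadgets. Replace each by a fixed gadget with rational weights whose signature, after a known scaling, is within $\zeta=\theta^3/2$ of the ideal one in every entry. Let $\widetilde Z$ be the correspondingly scaled partition function.

A maximum cut gives

$$\widetilde Z\ge2^{-2M}\theta^{M-c^*}.$$

For the upper bound, fix an orientation of the edges between cells. Suppose that $k$ cells lie outside their ideal supports, and call these cells bad. Each good vertex cell defines a side of a cut. Assign sides to the bad vertex cells arbitrarily.

This cut leaves at least $M-c^*$ edges of $G$ uncut. At most $3k$ edges of $G$ have a bad edge cell or a bad endpoint. So the orientation has weight at most

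$$2^{2M}\zeta^k\theta^{M-c^*-3k}\le2^{2M}\theta^{M-c^*}.$$

There are $2^{4M}$ orientations, and therefore

$$\big|\ln\widetilde Z-(M-c^*)\ln\theta\big|\le6M\ln2 .$$

Fix $\theta$ so small that $(6\ln2+1)/|\ln\theta|<\kappa$. An estimate of $\widetilde Z$ within a factor $e^M$ then determines $c^*$ within additive error $\kappa M$.

The instance has $m\le CM$ edges, where $C$ depends only on $\mathcal F$. By (K3), approximation within a factor $e^{m/C}$ is NP-hard. ∎

The reduction has linear size. Combine it with sparsification [16], the quasi-linear PCP theorem [11], and the standard linear-size gap reductions to cubic Max-Cut. Under the randomized Exponential Time Hypothesis, case (c) then has no constant-factor approximation in time $2^{m^{1-\gamma}}$ for any $\gamma>0$. So the subexponential scheme of case (b) extends to no set in case (c) under that hypothesis.

## 8 Conclusion

We have classified all nonnegative edge-weighted #EO problems as exactly solvable, approximable in subexponential time, or NP-hard to approximate within an exponential factor. Outside the solvable sets, the only obstruction is a six-vertex gadget outside the disordered phase.

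Three questions remain. The first is whether every disordered set has an FPRAS, as the permanent does [17]. A mixing bound polynomial in $1/\varepsilon$ in Lemma 14 would give one, by taking $\varepsilon=1/m$.

The second is whether it is decidable that a given finite set is disordered. Enumerating gadgets will find a violation if there is one, but we have no bound on its size.

The third concerns signatures that are not homogeneous, as in the eight-vertex model. There Lemma 15 can fail because of odd-set constraints, such as those for perfect matchings in non-bipartite graphs.
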